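\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\U}{\mathscr U}
\newcommand{\cC}{\mathscr C}
\newcommand{\cL}{\mathscr L}
\newcommand{\cI}{\mathscr I}
\newcommand{\cM}{\mathscr M}
\newcommand{\cD}{\mathscr D}
\newcommand{\cR}{\mathscr R}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\se}{\mathsf e}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dom}{dom}
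\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\LIM}{LIM}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\Tw}{\Tr^{\sharp}}

\begin{document}

\title[Cheeger-M\"uller theorem beyond the Witt condition]
{Cheeger-M\"uller theorem on manifolds with cusps beyond the Witt condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the renormalized Ray-Singer torsion of a manifold with cusps with
its Reidemeister torsion, in every dimension and without any Witt or acyclicity
condition. For unimodular flat bundles the two agree up to the torsion of the
cross section and an explicit constant. For arbitrary flat bundles we reduce the
comparison to the Bismut-Zhang theorem on the double. The result covers all
hyperbolic manifolds of finite volume and all finite dimensional representations
of the isometry group, including the trivial one. We first prove a heat trace
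expansion that is uniform as the cross section collapses. We then prove a gluing
formula of finite rank, which allows continuous spectrum down to zero. The
theorem follows by combining the two on the double.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ray and Singer \cite{RS} attached to a closed Riemannian manifold with a flat
vector bundle a weighted product of determinants of Hodge Laplacians, and
conjectured that it equals the Reidemeister torsion. Cheeger \cite{Che} and
M\"uller \cite{Mu1} proved this for unitary holonomy. M\"uller \cite{Mu2}
extended it to unimodular holonomy, and Bismut and Zhang \cite{BZ} treated every
flat bundle in every dimension. \medskip

On a manifold with cusps the heat operator is in general not of trace class,
and analytic torsion has to be renormalized. Vertman \cite{Ver} proved a
Cheeger-M\"uller theorem for unitary bundles in odd dimensions under the Witt
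condition, which says that the cross section has no cohomology in the middle
degree. Albin, Rochon and Sher \cite{ARS2} obtained such a theorem for unimodular
Witt bundles and asymptotically cuspidal metrics, again in odd dimensions. In
\cite{ARS1} they treated fibered cusps with acyclic fibers. \medskip

For hyperbolic manifolds of finite volume, the renormalized torsion was studied
by M\"uller and Pfaff \cite{MP}. Pfaff \cite{Pf} and M\"uller and Rochon
\cite{MR1} related it to Reidemeister torsion in odd dimensions, for
representations that are not invariant under the Cartan involution. See also
\cite{MR2} for other groups of rational rank one, and Raimbault \cite{Rai} for an
asymptotic comparison. For trivial coefficients in dimension three, Calegari and
Venkatesh \cite[Theorem 6.8.3]{CV} proved a relative formula for two manifolds
with isometric cusps. According to \cite{ARS2}, Venkatesh has pointed out that an
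absolute formula in that case can in principle be extracted from their proof.
\medskip

Apart from \cite{CV}, these theorems require that the continuous spectrum stays
away from zero. This excludes, for instance, the trivial bundle over every
orientable cusped hyperbolic three-manifold. We remove that requirement, together
with the restrictions on the dimension and on the holonomy. The results are
Theorems \ref{main} and \ref{general}. \medskip

Several ingredients have precedents. We split the de Rham complex of the cusp as
in \cite{Ver}, and cut off its constant term following Lax and Phillips
\cite{LP}. We degenerate the double as in \cite{ARS1,ARS2}, though without a
microlocal calculus. Our gluing formula is a finite rank relative of those of
Vishik \cite{Vi} and Lesch \cite{Les}, and its proof uses a Neumann-to-Dirichlet
matrix in the manner of \cite{BFK1,MuMu}. Normalizing cohomology classes by their
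limiting values is familiar from cylindrical ends, cf. Hassell \cite{Ha}. \medskip

The results are stated in \S\ref{pre}. In \S\ref{complex} we decompose the de
Rham complex, and in \S\ref{heat} we expand the heat trace of its non-invariant
part. The gluing formula is proved in \S\ref{gluing}, and the torsion of the
invariant part is computed in \S\ref{oned}. We study the degenerating double in
\S\ref{double} and perturbations of the metrics in \S\ref{stability}. The proof
is completed in \S\ref{final}.

\begin{remark}
We do not treat fibered cusps over a base of positive dimension. The results of
\cite{ARS1,MR2} on such ends are not contained in ours.
\end{remark}

\section{Preliminaries and statement of the main results}\label{pre}

\subsection{Manifolds with cusps}

Let $M=K\cup_N\U$ be a manifold without boundary of dimension $m=n+1\ge2$,
where $K$ is compact with boundary $N$ and $\U=[0,\infty)_r\times N$. The cross
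section $N$ may be disconnected. We fix a collar $[-1,0]\times N\subset K$ and
put $r=-1$ on the rest of $K$. Let $E$ be a flat complex vector bundle over $M$.
Over $[-1,\infty)\times N$ we identify it with the pullback of $E|_N$. \medskip

Fix a Riemannian metric $g^N$, a Hermitian metric $h^N$ on $E|_N$, and a finite
orthogonal splitting $E|_N=\bigoplus_{w\in\R}E_w$. We assume that the de Rham
differential of $N$ has the form
\[
d_N=\fd+\nu,\qquad [\nu,\square]=0,\qquad \square:=(\fd+\fd^*)^2,
\]
where $\fd$ preserves each $\Omega^*(N,E_w)$ and $\nu$ is exterior multiplication
by a one-form with values in $\bigoplus_w\operatorname{Hom}(E_w,E_{w+1})$. The
model metrics are
\begin{equation}\label{model}
g_0=dr^2+e^{-2r}g^N,\qquad h_0=\bigoplus\nolimits_w e^{-2wr}\,h^N|_{E_w}.
\end{equation}

\begin{defn}
A Riemannian metric $g$ on $M$ and a Hermitian metric $h$ on $E$ form a
\emph{cusp structure} if $g=g_0(e^{\alpha_g}\cdot,\cdot)$ and
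$h=h_0(e^{\alpha_h}\cdot,\cdot)$ over $\U$, with self-adjoint $\alpha_g,\alpha_h$
such that for some $\kappa>1$ and all $j\ge0$
\begin{equation}\label{decay}
|\nabla^j\alpha_g|+|\nabla^j\alpha_h|=O(e^{(j-\kappa)r}).
\end{equation}
Norms and derivatives refer to $g_0$, $h_0$ and the flat connection. The
structure is \emph{exact} if $(g,h)=(g_0,h_0)$ on $[-1,\infty)\times N$.
\end{defn}

\begin{example}\label{ex}
(i) For every $E$, $g^N$ and $h^N$ one may take $E|_N=E_0$ and $\nu=0$. This
includes the metrics of \cite{Ver}, where $x=e^r$, and the even metrics of
\cite{ARS2}, where $\kappa=2$.

(ii) Let $M=\Gamma\backslash\mathbb H^m$ be a hyperbolic manifold of finite
volume, with $\Gamma$ a lattice in $\mathrm{SO}_0(m,1)$ or $\mathrm{Spin}(m,1)$.
Let $E$ come from a finite dimensional representation $\pi$ of that group, with
the metric of Matsushima and Murakami \cite{MM}. Then $N$ is flat, the $E_w$ are
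the weight spaces of the split torus, and $\fd$ comes from a unitary flat
connection. Moreover $\nu=\sum dy_i\wedge\pi(X_i)$, where the $X_i$ generate the
horospherical translations. This operator has constant coefficients and commutes
with $\square$. The structure is exact and $\det h$ is flat.
\end{example}

\subsection{Cohomology of the cross section and of the cusp}

Let $W$ act on $\Omega^p(N,E_w)$ as multiplication by $\frac n2-p+w$. Then $\fd$
lowers the eigenvalue of $W$ by one and $\nu$ preserves it. Hence
$\fd^2=\nu^2=\fd\nu+\nu\fd=0$, and $W$ commutes with $\square$. Put
$V:=\ker\square$. The finite dimensional complex $(V,\nu)$ is an orthogonal sum
of pieces of two kinds.
\begin{itemize}
\item A \emph{line} of type $(p,c)$ is spanned by a unit vector $v$ of degree $p$
with $Wv=cv$ and $\nu v=\nu^*v=0$.
\item A \emph{pair} of type $(p,c,\sigma)$ is spanned by unit vectors $v,v'$ of
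degrees $p,p+1$ on which $W=c$, with $\nu v=\sigma v'$ and $\sigma>0$.
\end{itemize}
By Lemma \ref{homotopy} below, the lines span the space of harmonic forms on $N$.
We identify this space with $H^*(N,E)$, give it the $L^2$ norm of $(g^N,h^N)$, and
split it as $H_+\oplus H_0\oplus H_-$ according to the sign of $c$. The Witt
condition is $H_0=0$. Writing $\chi$ for Euler characteristics, we put
\begin{equation}\label{constant}
\begin{split}
\fc:={}&\frac12\sum_{\text{lines},\ c\ne0}(-1)^p\sgn(c)\Big(p+\frac12\Big)\log(2|c|)\\
&-\frac12\sum_{\text{pairs}}(-1)^p\arsinh\frac c\sigma-\frac{\chi(H_0)}4\log2 .
\end{split}
\end{equation}

For a graded space $F$ we write $\det F=\bigotimes_q(\det F^q)^{(-1)^{q+1}}$.
Exact sequences identify determinant lines canonically up to sign. \medskip

Let $\cD$ be the complex of forms $\omega$ on $M$ such that $\omega$ and
$d\omega$ are locally $L^2$, and their $H_-$-components are $L^2$ on $\U$. Denote
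its cohomology by $IH^*(M,E)$. For $c<0$ the map
$\partial_r+c:H^1(0,\infty)\to L^2(0,\infty)$ is bijective. Hence the quotient of
the complex of all locally $L^2$ forms by $\cD$ has cohomology $H_-$, and there
is an exact sequence
\begin{equation}\label{IH}
\cdots\to IH^q(M,E)\to H^q(M,E)\to H^q_-\to IH^{q+1}(M,E)\to\cdots .
\end{equation}
The middle map is restriction to $N$ followed by projection. The connecting map
sends $v$ to $[d(\rho v)]$, where $\rho(r)$ vanishes on $K$ and equals $1$ for
large $r$. In Example \ref{ex}(i), $IH^*(M,E)$ is the intersection cohomology of
the cone compactification $M^*$, for the middle perversity that keeps the degrees
$p\le n/2$ of the link.

\subsection{Renormalized analytic torsion}

Call a continuous function $\theta$ on $(0,\infty)$ \emph{admissible} if, for some
$\varepsilon>0$ and constants $a_j,\theta_\infty$,
\[
\theta(t)=\sum_{j=0}^m a_jt^{-j/2}+O(t^\varepsilon)\quad(t\to0),\qquad
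\int_1^\infty|\theta(t)-\theta_\infty|\frac{dt}t<\infty .
\]
For such $\theta$ we define, by analytic continuation in $s$,
\[
\fz(\theta):=\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}(\theta-\theta_\infty)\,dt
+\int_1^\infty(\theta-\theta_\infty)\frac{dt}t .
\]
For an operator $A$ preserving the degree put $\Tw A=\sum_q(-1)^qq\Tr A_q$. Let
$D=d+d^*$ and $\Delta=D^2$.

\begin{thm}\label{existence}
For every cusp structure the following holds.
\begin{enumerate}
\item As $L\to\infty$, $\Tw(1_{r\le L}\,e^{-t\Delta})=a(t)L+\theta_M(t)+o(1)$,
and $\theta_M$ is admissible.
\item The sequence $0\to\ker\Delta_q\to IH^q(M,E)\to H^q_0$ is exact, where the
last map is restriction to $N$ followed by projection.
\end{enumerate}
\end{thm}

The $L^2$ norms on $\ker\Delta$ and on the image of $IH^*(M,E)$ in $H_0$ define a
norm on $\det IH^*(M,E)$. By \eqref{IH} we have
$\det H^*(M,E)=\det IH^*(M,E)\otimes\det H_-$. The $L^2$ norm of $H_-$ therefore
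yields a norm $|\cdot|_M$ on $\det H^*(M,E)$.

\begin{defn}
The renormalized analytic torsion and the Ray-Singer norm are
\[
\log T(M,E):=\tfrac12\fz(\theta_M),\qquad \|\cdot\|^{RS}_M:=T(M,E)\,|\cdot|_M .
\]
\end{defn}

Since $\fz$ is linear, this agrees with the degree by degree definition in
\cite{Ver}. Under the Witt condition $IH^*(M,E)=\ker\Delta$, and we recover the
usual $L^2$ norm. The same formulas, with $\theta=\Tw e^{-t\Delta}$ and the $L^2$
norm on cohomology, define $T$ and $\|\cdot\|^{RS}$ for closed manifolds and for
Hilbert complexes \cite{BL} with discrete spectrum and admissible $\theta$.

\subsection{The Cheeger-M\"uller theorem}

Suppose that $\det h$ is flat, so that $E$ is unimodular. A triangulation of $K$,
with unit volume elements in the fibers of $E$, defines the Reidemeister norm
$\|\cdot\|^R_M$ on $\det H^*(M,E)$. Let $\tau(N,E)$ be the Reidemeister norm of an
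element of $\det H^*(N,E)$ of unit $L^2$ norm. Our first main result is the
following.

\begin{thm}\label{main}
Let $(g,h)$ be a cusp structure on a manifold of any dimension $m\geq 2$, with
$\det h$ flat. Then
\[
\log\frac{\|\cdot\|^{RS}_M}{\|\cdot\|^R_M}=-\frac12\log\tau(N,E)+\fc .
\]
\end{thm}

For a general flat bundle we compare with the double. Fix an even smooth function
$\psi_0$ with $\psi_0(y)=|y|$ for $|y|\ge1$. For $R\ge4$ put
\[
DM_R:=K\cup([0,2R]\times N)\cup K,\qquad \varphi_R(r):=R-\psi_0(r-R).
\]
On $[0,2R]\times N$ take the metrics \eqref{model}, with $\varphi_R(r)$ in place
of $r$ in the exponentials. Perturb them on each half by $\rho(r-R)\alpha_g$ and
$\rho(r-R)\alpha_h$, where $\rho$ is a fixed cutoff equal to $1$ on $(-\infty,-3]$
and to $0$ on $[-2,\infty)$. On both copies of $K$ keep $(g,h)$. The
Mayer-Vietoris sequence identifies $\det H^*(DM_R,E)$ with
$\det H^*(M,E)^{\otimes2}\otimes\det H^*(N,E)^{-1}$.

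\begin{thm}\label{general}
Let $E$ be any flat bundle and $(g,h)$ any cusp structure. Let
$0\neq\xi\in\det H^*(M,E)$, and let $\eta\in\det H^*(N,E)$ have unit $L^2$ norm. Then
\[
\log\|\xi\|^{RS}_M=\frac12\lim_{R\to\infty}
\log\|\xi\otimes\xi\otimes\eta^{-1}\|^{RS}_{DM_R}+\fc .
\]
\end{thm}

The theorem of Bismut and Zhang \cite[Theorem 0.2]{BZ} expresses the norm on the
right through the Milnor norm and a local integral. If $m$ is odd, that norm does
not depend on the metrics \cite[Theorem 0.1]{BZ}, and no limit is needed.

\subsection{Special cases}

In the setting of \cite{Ver} there are no pairs, and Poincar\'e duality gives
$\tau(N,E)=1$ and $b_p=b_{n-p}$ for $b_p=\dim H^p(N,E)$.

\begin{cor}\label{unitary}
Let $M$ be oriented of odd dimension, and let $h$ be flat. Then
\[
\log\frac{\|\cdot\|^{RS}_M}{\|\cdot\|^R_M}=
\sum_{p\ne n/2}\frac{(-1)^{p+1}}2\,b_p\Big|\frac n2-p\Big|\log|n-2p|
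-\frac{(-1)^{n/2}}4\,b_{n/2}\log2 .
\]
\end{cor}

By Mayer-Vietoris, the intersection R-torsion norm of $M^*$ is $\|\cdot\|^R_M$
times the torsion of the cone over $N$, divided by $\tau(N,E)$. For $b_{n/2}=0$
the corollary is therefore the main theorem of \cite{Ver}. The formula in the
arXiv version of \cite[Theorem 1]{ARS2} has the same terms and a further multiple
of $\log2$. That term is absent both here and in \cite{Ver}, and we have not
traced its origin.

\begin{cor}
Theorem \ref{main} holds for every hyperbolic manifold of finite volume and every
representation as in Example \ref{ex}(ii). In particular, for the trivial line
bundle over an orientable hyperbolic three-manifold with $k$ cusps,
$\|\cdot\|^{RS}_M=2^{-k/2}\|\cdot\|^R_M$.
\end{cor}

\begin{remark}
For $\pi=\operatorname{Sym}^{2l}\mathbb C^2$ in dimension three, each cusp has
lines of types $(0,l+1)$, $(1,\pm l)$ and $(2,-l-1)$. Its pairs have types
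$(0,j+1,\sigma_j)$ and $(1,j,\sigma_j)$, where $-l\le j<l$ and
$\sigma_j^2=2l(l+1)-2j(j+1)$. For $l\ge1$ it contributes to $e^{\fc}$ the factor
\[
\frac1{2l+2}\prod_{j=-l}^{l-1}
\Bigg(\frac{\sqrt{\sigma_j^2+(j+1)^2}-j-1}{\sqrt{\sigma_j^2+j^2}-j}\Bigg)^{1/2}.
\]
This is the number $b(l)$ that appears in the introduction of \cite{MR1}.
\end{remark}

\section{The de Rham complex of a cusp}\label{complex}

Until the end of \S\ref{double} the cusp structure is exact. Constants $C$ do not
depend on $R$.

\subsection{Separation of variables}

Replace $r$ in the exponentials of \eqref{model} by a smooth function
$\varphi(r)$ that is bounded below and has bounded derivatives of positive order.
Multiplication by $e^{-\varphi W}$ transforms the $L^2$ norm into that of the
product metrics. Write $\se=dr\wedge$, which anticommutes with $\fd$, $\nu$ and
their adjoints. In this picture
\begin{align}
d&=\se(\partial_r+\varphi'W)+e^\varphi\fd+\nu,\notag\\
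\Delta&=-\partial_r^2+e^{2\varphi}\square+e^\varphi B_1+B_0,\label{laplace}
\end{align}
where, with braces denoting anticommutators,
\begin{align*}
B_1&=\{\fd,\nu^*\}+\{\fd^*,\nu\}+2\varphi'(\se\fd^*-\se^*\fd),\\
B_0&=\varphi'^2W^2+\varphi''[\se,\se^*]W+(\nu+\nu^*)^2 .
\end{align*}
All these operators commute with $\square$. The complex thus splits orthogonally
into its \emph{invariant part}, with values in $V$, and the parts with values in
$V_\mu=\ker(\square-\mu^2)$, $\mu>0$. On $V_\mu$ we have $\|B_1\|\le C\mu$ and
$\|B_0\|\le C$. So for $V_\mu$-valued forms of compact support, and also for
$\mu=0$,
\begin{equation}\label{lower}
\|D\omega\|^2\ge\int|\partial_r\omega|^2+\big(\tfrac12e^{2\varphi}\mu^2-C\big)|\omega|^2\,dr .
\end{equation}

\begin{lemma}\label{homotopy}
The inclusion $(V,\nu)\to(\Omega^*(N,E),d_N)$ is a quasi-isomorphism. On
$V^\perp$-valued forms there is an operator $\Xi$, acting on each slice
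$\{r\}\times N$, with $d\,\Xi+\Xi d=1$ and $\|\Xi(r)\|\le Ce^{-\varphi(r)}$.
\end{lemma}

\begin{proof}
We have $\{d_N,\fd^*\}=\square+Z$, where $Z=\{\nu,\fd^*\}$ has order one, commutes
with $\square$, and raises $W$ by one. In particular $Z$ is nilpotent. As
$\square+Z$ commutes with $d_N$ and $\fd^*$, the finite sum
\[
\fd^*(\square+Z)^{-1}=\sum\nolimits_j(-1)^j\fd^*Z^j\square^{-j-1}
\]
is a bounded contracting homotopy for $d_N$ on $V^\perp$. It anticommutes with
$\se\partial_r$. Conjugation by $e^{-\varphi W}$ multiplies its $j$-th term by
$e^{-(j+1)\varphi}$.
\end{proof}

\subsection{Cutting off the invariant part}

We cut the invariant part of the $L^2$ de Rham complex of $M$ at $r=0$, and that
of $DM_R$ at $r=0$ and $r=2R$. This gives the following Hilbert complexes, each
with the maximal domain for $d$.
\begin{itemize}
\item $\cC$ consists of the forms on $M$ without invariant part over $r>0$.
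\item $\cC_R$ consists of the forms on $DM_R$ without invariant part over $0<r<2R$.
\item $\cL(F)$ consists of the $F$-valued forms on $[0,\infty)$, with $\varphi=r$.
Here $F\subset V$ is a sum of lines and pairs.
\item $\cI_R$ consists of the $V$-valued forms on $[0,2R]$, with $\varphi=\varphi_R$.
\end{itemize}
For $\omega\in\dom d$, the tangential component of the invariant part is of class
$H^1$ in $r$. Its value $\iota\omega$ at a cut defines a chain map to $(V,\nu)$.
Let $\ell$ denote the difference of the values from the two sides of each cut.
The $L^2$ de Rham complexes of $M$ and $DM_R$ are then
\begin{equation}\label{cut}
\ker\big(\ell:\cC\oplus\cL(V)\to V\big),\qquad
\ker\big(\ell:\cC_R\oplus\cI_R\to V\oplus V\big).
\end{equation}

We also need two models on the line. Let $\psi\in C^\infty(\R)$ satisfy
$\psi(y)\ge|y|-C$ and have bounded derivatives of positive order. Let
$\cM_R^\psi$ be the complex of $V^\perp$-valued forms on $\R$ with
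$\varphi=R+\psi$. We fix one such function $\psi_1$ equal to $-\psi_0$ on
$[-3,3]$, and another $\psi_2$ equal to $y$ on $[-3,\infty)$. With $y=r-R$, these
models agree with $\cC_R$ and with $\cC$, respectively, over the stated intervals.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Restriction to $K$ gives $H^*(\cC)=H^*(M,E)$ and
$H^*(\cC_R)=H^*(M,E)^{\oplus2}$. The map $\iota$ induces restriction to $N$.
\item For $\cC$, $\cC_R$ and $\cM_R^\psi$ one has $\Tr e^{-t\Delta}\le Ct^{-(m+1)/2}$
for $t\le1$.
\item Suppose that two of these complexes agree over the $1$-neighborhood of an
interval $J$ of values of $r$. Then their traces $\Tw(1_Je^{-t\Delta})$ differ by
at most $Ct$ for $t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restriction onto the maximal $L^2$ complex of $K$ is surjective, by reflection
in the collar. Its kernel consists of $V^\perp$-valued forms supported over the
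end, and is contracted by $\Xi$. The same argument applies to $\cC_R$.

(2) If $\sum\rho_i^2=1$ for finitely many cutoffs $\rho_i(r)$, then
$\sum\|D\rho_i\omega\|^2\le\|D\omega\|^2+C\|\omega\|^2$. By min-max we may thus cut
the collars and estimate the pieces separately. The compact pieces, including the
invariant part over the collars, do not depend on $R$ and obey Weyl's law. For the
rest use \eqref{lower} and the bound
$\Tr e^{-t(-\partial^2+P)}\le(4\pi t)^{-1/2}\int e^{-tP}$ for scalar $P$ \cite{Sim}.
Since $\sum_{\mu>0}\mu^{-m}\dim V_\mu<\infty$, their total trace is at most
$Ct^{-1/2}\int(te^{2\varphi})^{-m/2}dr$. Finally $\int e^{-m\varphi}dr\le C$.

(3) Lipschitz functions $f(r)$ preserve $\dom D$, and
$\|[D,f]\|\le\|f'\|_\infty$. Hence $e^{isD}$ propagates with speed at most one in
$r$. As in \cite{CGT}, write $e^{-tx^2}=f_t(x)+\tilde f_t(x)$ with even summands,
where the Fourier transform of $f_t$ is supported in $(-1,1)$ and
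$|\tilde f_t(x)|\le Ct(1+x^2)^{-m-1}$. The operator $f_t(D)1_J$ is the same for
both complexes. By (2), the trace norm of $\tilde f_t(D)$ is at most $Ct$.
\end{proof}

\section{Uniform heat trace asymptotics}\label{heat}

The next result shows that the collapsing part of the cusp contributes nothing to
the torsion at small times.

\begin{prop}\label{uniform}
Let $J\subset\R$ be an interval. For the complex $\cM_R^\psi$ and $0<t\le1$,
\[
\Tw(1_Je^{-t\Delta})=\sum_{j=0}^na_j(R)\,t^{-j/2}+O(t^{1/4}e^{-R/2}),\qquad
a_j(R)=O(e^{-R}),
\]
uniformly in $t$ and $R\geq 4$.
\end{prop}

\begin{proof}
On $V_\mu$-valued forms, \eqref{laplace} is a Schr\"odinger operator with a matrix
potential that is bounded below. By the Feynman-Kac formula \cite{Sim}, its heat
kernel at $(y,y)$ equals $(4\pi t)^{-1/2}F(\sqrt t,z)$, where
$z=\sqrt t\,\mu e^{\varphi(y)}$ and
\[
F(\tau,z)=\mathbb E\Big[e^{-z^2\int_0^1e^{2\Psi_s}ds}\;
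\mathcal T\!\exp\Big(-\int_0^1\big(\tau ze^{\Psi_s}\mu^{-1}B_1+\tau^2B_0\big)(y+\tau X_s)\,ds\Big)\Big].
\]
Here $X$ is a Brownian bridge from $0$ to $0$, $\mathcal T\!\exp$ is the ordered
exponential, and $\Psi_s=\psi(y+\tau X_s)-\psi(y)$. We treat $\tau\in[0,1]$ and $z$
as independent variables. \medskip

The ordered exponential has norm at most $C\exp(\frac12z^2\int e^{2\Psi_s})$, and
$|\Psi_s|\le C\|X\|_\infty$. Each $\tau$-derivative costs a factor
$C(1+z)^2e^{C\|X\|_\infty}$. So the $k$-th derivative of the integrand is at most
\[
C_k(1+z)^{2k}e^{C_k\|X\|_\infty}\exp\big(-\tfrac12z^2e^{-C\|X\|_\infty}\big)
\le C_k'(1+z)^{-m}e^{C_k'\|X\|_\infty}.
\]
All exponential moments of $\|X\|_\infty$ are finite. Therefore
\[
F(\tau,z)=\sum_{k=0}^{n+2}\tau^kF_k(z)+O\big(\tau^{n+3}(1+z)^{-m}\big),
\]
uniformly in $y$ and $\mu$. After multiplying by $t^{-1/2}$, summing over $\mu$
and integrating in $y$, the remainder contributes $O(t^{1/2}e^{-mR})$. \medskip

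The first two coefficients are $F_0=e^{-z^2}$ and, since $\mathbb EX_s=0$,
$F_1=-ze^{-z^2}\mu^{-1}B_1(y)$. On $\Lambda(dr)\otimes V_\mu$ we have
$\Tw1=-\chi(V_\mu)=0$, because $(V_\mu,\fd)$ is acyclic. We also have $\Tw B_1=0$,
because every term of $B_1$ shifts $W$ by $\pm1$. So $F_0$ and $F_1$ contribute
nothing. \medskip

For $k\ge2$, $F_k$ is a finite sum of terms $a(y)z^{2i}(z/\mu)^je^{-z^2}Q$. Here
$a$ is a polynomial in the derivatives of $\psi$, hence bounded, and $Q$ is a
fixed differential operator on $N$ of order at most $j$ that commutes with
$\square$. After summation over $\mu$, such a term contributes a constant times
\[
t^{(k-1)/2}\int_Ja(y)\,f\big(te^{2R+2\psi(y)}\big)\,dy,\qquad
f(s):=s^{i+j/2}\,\Tw\big(Q\,\square^ie^{-s\square}|_{V^\perp}\big).
\]
The function $f$ decays exponentially at infinity. By the heat expansion on the
closed manifold $N$, $f(s)\sim\sum_{l\ge-n}f_ls^{l/2}$ as $s\to0$. Consequently
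\[
\Big|f(s)-\sum_{-n\le l\le1-k}f_ls^{l/2}\Big|\le Cs^{(1-k)/2+1/4}\qquad\text{for all }s>0 .
\]
All exponents here are at most $-1/4$, so the $y$-integrals converge. The term
$f_l$ gives a multiple of $e^{lR}t^{(k-1+l)/2}$, with $l\le-1$ and
$-n\le k-1+l\le0$. The error is $O(t^{1/4}e^{-R/2})$.
\end{proof}

\section{A gluing formula of finite rank}\label{gluing}

Let $(\mathscr A,d)$ be a Hilbert complex and $F$ a finite dimensional Hilbert
complex. Let $\ell:\dom d\to F$ be a surjective chain map that is continuous in
the graph norm and has dense kernel. Then $\mathscr A'=\ker\ell$ is a Hilbert
complex, whose Laplacian we call $\Delta'$. For $\lambda>0$ equip $\dom d$ with
the norm $\|\omega\|_\lambda^2=\|d\omega\|^2+\lambda\|\omega\|^2$. Taking adjoints
in this norm, put
\[
G_q(\lambda):=\ell_q\ell_q^*,\qquad f_q(\lambda):=\log\det G_q(\lambda).
\]

\subsection{The relative heat trace}

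\begin{lemma}\label{krein}
The difference of the resolvents has finite rank, and
\[
\Tw\big((\Delta'+\lambda)^{-1}-(\Delta+\lambda)^{-1}\big)
=-\sum_q(-1)^q\Big(f_q'(\lambda)+\frac{(q+1)\dim F^q}\lambda\Big).
\]
\end{lemma}

\begin{proof}
Fix $q$, let $Y=\ell_q^*$, and write $\dagger$ for adjoints in the original inner
products. With respect to $\langle\cdot,\cdot\rangle_\lambda$, the vector
$(d^*d+\lambda)^{-1}x$ represents the functional $\langle x,\cdot\rangle$. If
$\tilde x$ represents $\langle x,d\,\cdot\rangle$, then
$\lambda(dd^*+\lambda)^{-1}x=x-d\tilde x$. Passing to $\mathscr A'$ applies to both
representatives the orthogonal projection $1-YG_q^{-1}\ell$ onto $\ker\ell$.

Now $\ell(d^*d+\lambda)^{-1}=Y^\dagger$ and $\ell\tilde x=(dY)^\dagger x$. So the
resolvent of $d_q^*d_q$ changes by $-YG_q^{-1}Y^\dagger$, and that of $d_qd_q^*$ by
$\lambda^{-1}(dY)G_q^{-1}(dY)^\dagger$. From $\partial_\lambda Y=-(d^*d+\lambda)^{-1}Y$
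we get $\partial_\lambda G_q=-Y^\dagger Y$. Also
$G_q=(dY)^\dagger dY+\lambda Y^\dagger Y$. The traces of the two changes are
therefore $f_q'$ and $f_q'+\lambda^{-1}\dim F^q$. Conclude with
$(\Delta+\lambda)^{-1}=(d^*d+\lambda)^{-1}+(dd^*+\lambda)^{-1}-\lambda^{-1}$.
\end{proof}

If a function equals $a\log\lambda+b+o(1)$ as $\lambda\to0$ or $\lambda\to\infty$,
we denote $b$ by $\LIM_0$ or $\LIM_\infty$. Let $\vartheta$ be bounded and
admissible, with Laplace transform $f'(\lambda)$. Then
\begin{equation}\label{LIM}
\fz(\vartheta)=\LIM_\infty f-\LIM_0f .
\end{equation}
Indeed, $\lambda\mapsto\fz(e^{-\lambda t}\vartheta)$ has derivative $-f'$. It
equals $-\vartheta(0+)\log\lambda+o(1)$ at infinity and
$\fz(\vartheta)-\vartheta_\infty\log\lambda+o(1)$ at zero.

\begin{prop}\label{relative}
Assume that each $G_q$ is meromorphic in $\sqrt\lambda$ near $0$, and that
\begin{equation}\label{large}
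G_q(\lambda)=2\lambda^{-1/2}+O(\lambda^{-1}),\qquad\lambda\to+\infty .
\end{equation}
Then $e^{-t\Delta'}-e^{-t\Delta}$ is of trace class,
$\vartheta(t)=\Tw(e^{-t\Delta'}-e^{-t\Delta})$ is admissible, and
\[
\fz(\vartheta)=\sum\nolimits_q(-1)^q\LIM_0f_q-\chi(F)\log2 .
\]
\end{prop}

\begin{proof}
With the bounded operator $L=\ell(1+d^*d)^{-1/2}$ we have
\begin{equation}\label{stieltjes}
G_q(\lambda)=L(1+d^*d)(d^*d+\lambda)^{-1}L^\dagger .
\end{equation}
So $G_q$ is holomorphic and invertible off $(-\infty,0]$, and
$\|G_q(\lambda)\|\le C\|G_q(|\lambda|)\|$ on closed subsectors. Lemma \ref{krein}
extends to these $\lambda$. The resolvent difference has bounded rank, hence trace
norm $O(|\lambda|^{-1})$ for $|\arg\lambda|\le3\pi/4$. Integrate it against
$e^{t\lambda}d\lambda/2\pi i$ over the boundary of
$\{|\arg\lambda|\le3\pi/4,\ |\lambda|\ge1/t\}$. This shows that the difference of
the heat operators is of trace class, that $\vartheta$ is bounded, and that its
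Laplace transform is the function in Lemma \ref{krein}.

For $|\lambda|\ge1$ the function $\lambda^{1/2}G_q-2$ is bounded on closed
subsectors, and it is $O(\lambda^{-1/2})$ on the real axis. By the three lines
theorem it is $O(|\lambda|^{-\varepsilon})$ on smaller subsectors. Cauchy's
estimate gives $f_q'=a/\lambda+O(|\lambda|^{-1-\varepsilon})$ at infinity. By
meromorphy, $f_q'=b/\lambda+O(|\lambda|^{-1/2})$ at zero. The contour integral now
shows that $\vartheta$ is a constant plus $O(t^\varepsilon)$ as $t\to0$, and a
constant plus $O(t^{-1/2})$ as $t\to\infty$. Apply \eqref{LIM}, with
$\LIM_\infty f_q=\dim F^q\log2$.
\end{proof}

\begin{lemma}\label{holds}
Condition \eqref{large} holds for the maps $\ell$ in \eqref{cut}. It also holds
when the gluing is performed only for a sum of lines and pairs $F\subset V$.
\end{lemma}

\begin{proof}
We have $\langle G_q^{-1}v,v\rangle=\min\{\|\omega\|_\lambda^2:\ell\omega=v\}$. Let
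$u$ be the tangential $F$-component of $\omega$ over the interval of length $2$
centered at a cut. The normal $F$-component of $d\omega$ is $u'$ plus terms of
order zero. For large $\lambda$ this gives
\[
\|\omega\|^2_\lambda\ge(1-C\lambda^{-1/2})\int|u'|^2+\lambda|u|^2\,dr .
\]
If $\omega=u$ is supported in that interval, the reverse inequality holds with
$1+C\lambda^{-1/2}$. With free or Dirichlet conditions at the outer ends, the
minimum of the integral over $u$ with jump $v$ is
$\frac12\lambda^{1/2}|v|^2(1+O(e^{-\sqrt\lambda}))$.
\end{proof}

\subsection{Gluing of Ray-Singer norms}

Call $\mathscr A$ \emph{Fredholm} if $0$ is not in the essential spectrum of
$\Delta$. Then $\mathscr A'$ is Fredholm by Lemma \ref{krein}, and $G_q$ is
meromorphic near $0$ by \eqref{stieltjes}.

\begin{thm}\label{glue}
Let $\mathscr A$ be Fredholm and assume \eqref{large}. Define the torsions of
$\mathscr A$ and $\mathscr A'$ by admissible functions $\theta$ and
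$\theta+\vartheta$. Under the identification given by the long exact sequence,
\[
\|\cdot\|^{RS}_{\mathscr A'}\otimes\|\cdot\|^{RS}_F
=2^{-\chi(F)/2}\,\|\cdot\|^{RS}_{\mathscr A}.
\]
\end{thm}

\begin{proof}
Write $|\cdot|$ for the $L^2$ norms on determinants of cohomology. By Proposition
\ref{relative} it suffices to show that
\begin{equation}\label{star}
\frac12\sum_q(-1)^q\LIM_0f_q=\log\frac{|\cdot|_{\mathscr A}}
{|\cdot|_{\mathscr A'}\otimes\|\cdot\|^{RS}_F}.
\end{equation}
Let $v\in F$ be a unit vector of lowest degree. Then $v^\perp$ is a subcomplex,
and we may impose first $\langle\ell\omega,v\rangle=0$ and then $\ell\omega=0$. The
matrix $G$ of the second step is a Schur complement of the original one, so the
left side of \eqref{star} is additive for the two steps. The right side is
additive too, since $\|\cdot\|^{RS}_F$ is the norm transported from $\det F$ and
the identifications of determinant lines are associative \cite{Mil}. We may
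therefore assume that $F=\mathbb C$, placed in degree $p$.

Now $\ell$ vanishes on exact forms. The Hodge decomposition gives
$G_p=A/\lambda+B+O(\lambda)$. Here $A$ is the squared norm of $\ell$ on
$\ker\Delta_p$, and $B=\sup|\ell\omega|^2/\|d\omega\|^2$ over coexact $\omega$.

If $A>0$, then $\LIM_0f_p=\log A$. The range of $d$ is unchanged, and the harmonic
forms of $\mathscr A'$ are those of $\mathscr A$ on which $\ell$ vanishes. The
harmonic lift of $1\in F$ orthogonal to them has norm $A^{-1/2}$. It enters with
exponent $(-1)^{p+1}$, which gives \eqref{star}.

If $A=0$, then $\LIM_0f_p=\log B$. The kernel of $d$ is unchanged, and its range
loses one dimension. The new harmonic form is $d\omega$, where $\omega$ minimizes
$\|d\omega\|$ subject to $\ell\omega=1$. It is orthogonal to $\ker\Delta_{p+1}$,
represents the image of $1$ under the connecting map, and has norm $B^{-1/2}$. It
enters the denominator with exponent $(-1)^p$, which again gives \eqref{star}.
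\end{proof}

\section{Analytic torsion of the invariant part}\label{oned}

Put $V_1:=V\ominus H_0$, $\chi_N:=\chi(V)$ and
$t_V:=\sum_{\text{pairs}}(-1)^p\log\sigma$. Thus $t_V$ is the logarithm of the
torsion of $(V,\nu)$. We define the torsion of $\cL(F)$ by the renormalized trace,
as in Theorem \ref{existence}.

\begin{prop}\label{explicit}
\begin{enumerate}
\item The complex $\cL(V_1)$ is Fredholm, and $\iota$ identifies its cohomology
with $H_+$. A unit element of $\det H_+$ has Ray-Singer norm
$\exp(\fc+\frac12t_V+\frac14\chi_N\log2)$.
\item The complex $\cL(H_0)$ has torsion $1$.
\item The cohomology of $\cI_R$ is $H^*(N,E)$, and
$\log\|\eta\|^{RS}_{\cI_R}=t_V+\frac12\chi_N\log2$ for $\eta$ of unit norm.
\end{enumerate}
\end{prop}

\begin{proof}
On a line or a pair, the Laplacian of $\cL$ is $-\partial_r^2+c^2+\sigma^2$, where
$\sigma=0$ for a line. The boundary condition is $u'+cu=0$ on tangential
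components and Dirichlet on normal components. With $k=\sqrt{c^2+\lambda}$, the
resolvent kernels of $-\partial_r^2+c^2$ are
\[
\frac1{2k}\big(e^{-k|r-r'|}+\beta e^{-k(r+r')}\big),
\]
where $\beta=(k+c)/(k-c)$ in the first case and $\beta=-1$ in the second. The
renormalized heat traces are accordingly $S-\frac14e^{-tc^2}$ and
$-\frac14e^{-tc^2}$, where $S(t)=\frac12(1+\operatorname{erf}(c\sqrt t))$. The
Laplace transform of $S$ is $\partial_\lambda\log(k-c)$.

For a line we get $\theta=(-1)^p(pS+\frac14e^{-tc^2})$. If $c=0$ this is
constant, which proves (2). If $c\ne0$, then \eqref{LIM} gives
$\fz(S)=\sgn(c)\log(2|c|)$, so
\[
\log T=\tfrac12(-1)^p\big(p\sgn(c)\log(2|c|)-\tfrac12\log|c|\big).
\]
There is no cohomology for $c<0$. For $c>0$ it is spanned by $e^{-cr}v$, whose
squared norm is $1/(2c)$. In both cases the logarithm of the Ray-Singer norm is
\[
\tfrac12(-1)^p\big(\sgn(c)(p+\tfrac12)\log(2|c|)+\tfrac12\log2\big).
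\]
A pair is acyclic and has $\theta=-(-1)^pe^{-t\sigma^2}S$. By \eqref{LIM},
\[
\log T=\tfrac12(-1)^p\log\big(\sqrt{c^2+\sigma^2}-c\big)
=\tfrac12(-1)^p\big(\log\sigma-\arsinh(c/\sigma)\big).
\]
Summation proves (1). \medskip

For a line in $\cI_R$ we have $\log T=\frac12(-1)^p\log\det P$, where
$P=(\partial_r+c\varphi_R')(-\partial_r+c\varphi_R')$ with Dirichlet conditions.
By \cite{BFK2}, $\det P=2y(2R)$, where $Py=0$, $y(0)=0$ and $y'(0)=1$. Here
$y=e^{c\varphi_R}\int_0^re^{-2c\varphi_R}$. Thus $y(2R)$ is the squared $L^2$ norm
of the class $v$, and the line contributes $\frac12(-1)^p\log2$. For a pair, the
complex is the tensor product of the pair with a complex of Euler characteristic
one. So $\theta=-(-1)^pe^{-t\sigma^2}$ and $\log T=(-1)^p\log\sigma$. This proves (3).
\end{proof}

\section{Degeneration of the double}\label{double}

\begin{thm}\label{limit}
The functions $\theta_{\cC}$ and $\theta_{\cC_R}$ are admissible, and
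\[
\lim_{R\to\infty}\|\xi\otimes\xi\|^{RS}_{\cC_R}=\big(\|\xi\|^{RS}_{\cC}\big)^2,
\qquad\xi\in\det H^*(M,E).
\]
\end{thm}

\begin{proof}
\emph{Convergence of the spectrum.} We compare the complexes by chain homotopies,
in the manner of Gromov and Shubin \cite{GS}. Let $\rho(r)$ equal $0$ for
$r\le R-3$ and $1$ for $r\ge R-2$, with $|\rho'|\le C$. On $DM_R$ use it on both
halves. On $\cC\oplus\cC$ and on $\cC_R$, Lemma \ref{homotopy} gives the chain map
\[
P:=1-d\rho\Xi-\rho\Xi d=1-\rho-\rho'\se\Xi .
\]
Its image is supported where the two complexes agree. So $P$ defines chain maps
$\Phi:\cC\oplus\cC\to\cC_R$ and $\Phi':\cC_R\to\cC\oplus\cC$. Both composites equal
$P^2=1-dS-Sd$, where $S=\rho\Xi(1+P)$. For some $\epsilon_R=O(e^{-R})$ we have
$\|S\|\le\epsilon_R$ and $\|\Phi\|,\|\Phi'\|\le1+\epsilon_R$.

The maps $\Phi$ and $\Phi'$ do not change forms on $K$. They therefore induce the
identity on $H^*(M,E)^{\oplus2}$, and the $L^2$ norms on cohomology converge.

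Let $\|[\omega]\|$ denote the distance from $\omega$ to $\ker d$. Then
\[
\|[\omega]\|\le(1+\epsilon_R)\|[\Phi\omega]\|+\epsilon_R\|d\omega\|,\qquad
\|d\Phi\omega\|\le(1+\epsilon_R)\|d\omega\| .
\]
Let $\lambda_j$ and $\lambda_j(R)$ be the $j$-th positive eigenvalues of
$d_q^*d_q$ on $\cC\oplus\cC$ and on $\cC_R$. Min-max on $\dom d/\ker d$ gives
\[
\lambda_j(R)^{-1/2}\ge(1+\epsilon_R)^{-2}\big(\lambda_j^{-1/2}-\epsilon_R\big),
\]
and the same inequality holds with the two complexes exchanged. Hence
$\lambda_j(R)\to\lambda_j$. Put $\delta_R:=\theta_{\cC_R}-2\theta_{\cC}$. With
Lemma \ref{basic}(2) we conclude that $\delta_R(t)\to0$ for each $t>0$, and that
$|\delta_R(t)|\le Ce^{-\varepsilon t}$ for $t\ge1$ and large $R$. \medskip

\emph{Small times.} Split $DM_R$ at $r=R\pm2$ and $M$ at $r=R-2$. By Lemma
\ref{basic}(3),
\[
\delta_R(t)=\Tw_{\cM_R^{\psi_1}}\big(1_{[-2,2]}e^{-t\Delta}\big)
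-2\Tw_{\cM_R^{\psi_2}}\big(1_{[-2,\infty)}e^{-t\Delta}\big)+O(t),
\]
uniformly in $R$. Proposition \ref{uniform} turns this into
\begin{equation}\label{delta}
\delta_R(t)=\sum_{j=0}^na_j(R)t^{-j/2}+e_R(t),\qquad
a_j(R)\to0,\quad|e_R(t)|\le Ct^{1/4}.
\end{equation}
The heat traces of $DM_R$ and $\cI_R$ are admissible. So is $\theta_{\cC_R}$, by
\eqref{cut}, Lemma \ref{holds} and Proposition \ref{relative}. Then \eqref{delta}
for one value of $R$ shows that $\theta_{\cC}$ is admissible.

Finally $e_R(t)\to0$ for each $t$, because $\delta_R(t)\to0$. With $\gamma$
denoting Euler's constant,
\[
\fz(\delta_R)=\gamma a_0(R)-\sum_{j\ge1}\frac2ja_j(R)
+\int_0^1e_R\frac{dt}t+\int_1^\infty\delta_R\frac{dt}t .
\]
This tends to zero by dominated convergence.
\end{proof}

\section{Stability under decaying variations of the metrics}\label{stability}

Now let $(g,h)$ be any cusp structure. We may assume $1<\kappa<2$. Extend
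$(g_0,h_0)$ to an exact structure on $M$, and extend $\alpha_g,\alpha_h$
accordingly. For $u\in[0,1]$ put $g_u=g_0(e^{u\alpha_g}\cdot,\cdot)$ and
$h_u=h_0(e^{u\alpha_h}\cdot,\cdot)$. The $L^2$ product of $(g_u,h_u)$ is
$\langle e^{u\alpha}\cdot,\cdot\rangle_0$, for a self-adjoint bundle endomorphism
$\alpha$ that obeys \eqref{decay}. Conjugating by $e^{u\alpha/2}$, we regard $d_u$,
$D_u$ and $\Delta_u$ as operators on one Hilbert space. In this section the
subscript of these operators is the parameter, and all estimates are uniform in it.
\medskip

Near a point at height $r$, rescale the metric by $e^{2r}$. By \eqref{decay}, balls
of a fixed small radius then have uniformly bounded geometry, including the bundle
metric. This has two consequences.

First, the interior elliptic estimate gives
$\|e^{-r}\nabla\omega\|\le C(\|D_u\omega\|+\|\omega\|)$. The operator $D_u-D_v$ has
first order coefficients $O(|u-v|e^{-\kappa r})$ and zeroth order coefficients
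$O(|u-v|e^{(1-\kappa)r})$. Hence the $D_u$ have a common domain with equivalent
graph norms, and $(D_u-D_v)e^{(\kappa-1)r}$ is bounded on that domain by $C|u-v|$.

Second, the local heat expansion holds uniformly on the rescaled balls \cite{CGT}.
On the diagonal and for $t\le e^{-2r}$, the heat kernel therefore equals
\begin{equation}\label{local}
\sum_{k=0}^m\mathsf a_k\,t^{(k-m)/2}+O\big(t^{1/2}e^{(m+1)r}\big),\qquad|\mathsf a_k|\le Ce^{kr}.
\end{equation}
Here the $\mathsf a_k$ are the usual local coefficients, and the expansion is stable
under $t\partial_t$. For larger $t$ we use a trace estimate. Let
$(\rho_j(r))_{j\ge-1}$ be a partition of unity with uniformly bounded derivatives,
where $\rho_j$ is supported in $|r-j|<1$.

\begin{lemma}\label{slab}
For $t\le1$ the trace norm of $\rho_je^{-t\Delta_u}$ is at most $Cw_j$, where
$w_j=t^{-1/2}(1+t^{-n/2}e^{-nj})$. In particular $e^{-\varepsilon r}e^{-t\Delta_u}$
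is of trace class for all $\varepsilon,t>0$.
\end{lemma}

\begin{proof}
By the semigroup property we may take $t$ small. Let $\cR=(\sqrt tD_u+i)^{-1}$ and
fix an integer $p>m$. Equivalence of the graph norms and \eqref{lower} show, for
$j\ge0$, that $(1-t\partial_r^2+te^{2j}\square)^{1/2}\rho_j\cR$ is uniformly
bounded. Here $\partial_r^2$ carries Dirichlet conditions at $j\pm1$. By Weyl's law
on $N$, the Schatten norm satisfies
\[
\|\rho_j\cR\|_p^p\le C\sum_{k\ge1}\sum_{\mu\ge0}\dim V_\mu\,
(1+tk^2+te^{2j}\mu^2)^{-p/2}\le Cw_j .
\]
For $j=-1$ the same bound follows from Weyl's law on $K$. Put $f=e^{-|r-j|}$. Since
$w_l\le e^{n|l-j|}w_j$ and $p>n$, summation over $l$ gives $\|f\cR\|_p^p\le Cw_j$.

We have $[D_u,f^k]=Z_kf^k$ with $Z_k$ bounded. For small $t$ this yields
$f^k\cR=\cR(1-\sqrt tZ_k\cR)^{-1}f^k$. So $f^p\cR^p$ is a product of $p$ factors
$f\cR(1-\sqrt tZ_k\cR)^{-1}$, and H\"older's inequality bounds its trace norm by
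$Cw_j$. The operators $\rho_jf^{-p}$ and $(\sqrt tD_u+i)^pe^{-t\Delta_u}$ are
uniformly bounded, which proves the claim.
\end{proof}

The kernels of the $\Delta_u$ are all identified with the reduced
$L^2$-cohomology. They are finite dimensional, by \eqref{cut} and Lemma
\ref{krein}. Write $|\cdot|_u$ for the $L^2$ norm on their determinant line.

\begin{prop}\label{anomaly}
The operator $e^{-t\Delta_1}-e^{-t\Delta_0}$ is of trace class. The function
$\vartheta=\Tw(e^{-t\Delta_1}-e^{-t\Delta_0})$ is admissible, and
\[
\frac12\fz(\vartheta)+\log\frac{|\cdot|_1}{|\cdot|_0}
=-\frac12\int_0^1\!\!\int_M\str(\alpha\,\mathsf a_m)\,d\mathrm{vol}_{g_u}\,du .
\]
The integrand is bounded by $Ce^{(1-\kappa)r}\,dr\,d\mathrm{vol}_{g^N}$ on $\U$.
The same formula holds on closed manifolds.
\end{prop}

\begin{proof}
Duhamel's formula reads
\[
e^{-t\Delta_u}-e^{-t\Delta_v}=-\int_0^te^{-s\Delta_u}
\big(D_u(D_u-D_v)+(D_u-D_v)D_v\big)e^{-(t-s)\Delta_v}\,ds .
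\]
By Lemma \ref{slab}, $(D_v+i)e^{(1-\kappa)r}D_v^ke^{-s\Delta_v}$ is of trace class.
So $(D_u-D_v)D_v^ke^{-s\Delta_v}$ has trace norm $O(|u-v|)$ for $s\in[t/2,t]$. Use
this on one half of the integral and its adjoint on the other, together with
$\|D_ue^{-s\Delta_u}\|\le s^{-1/2}$. It follows that $e^{-t\Delta_u}-e^{-t\Delta_0}$
is differentiable in trace norm.

We have $\partial_ud_u=\frac12[\alpha,d_u]$. Cyclicity of the trace gives, as in
\cite{RS},
\[
\partial_u\Tw(e^{-t\Delta_u}-e^{-t\Delta_0})=-t\Str(\alpha\Delta_ue^{-t\Delta_u})
=t\partial_t\beta_u(t),\qquad\beta_u(t):=\Str(\alpha e^{-t\Delta_u}).
\]
By the spectral theorem,
$\int_1^\infty|\partial_t\beta_u|\,dt\le\Tr(|\alpha|e^{-\Delta_u})\le C$. Moreover
$\beta_u(\infty)=\Str(\alpha|_{\ker\Delta_u})=-2\partial_u\log|\cdot|_u$.

For small $t$, use \eqref{local} where $e^{-2r}\ge t$ and Lemma \ref{slab} where
$e^{-2r}<t$. The volume form is comparable to $e^{-nr}dr\,d\mathrm{vol}_{g^N}$. The
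errors from the two regions are at most constant multiples of
\[
t^{1/2}\int_{e^{-2r}\ge t}e^{(2-\kappa)r}dr\qquad\text{and}\qquad
t^{-1/2}\int_{e^{-2r}<t}e^{-\kappa r}dr .
\]
Extending the integrals of the $\mathsf a_k$ over the second region costs
$t^{(k-m)/2}\int_{e^{-2r}<t}e^{(k-n-\kappa)r}dr$. All three are
$O(t^{(\kappa-1)/2})$. Thus
\[
\beta_u(t)=\sum_{k=0}^mt^{(k-m)/2}\int_M\str(\alpha\,\mathsf a_k)\,d\mathrm{vol}_{g_u}
+O(t^{(\kappa-1)/2}).
\]
The same argument shows that this expansion is stable under $t\partial_t$. Hence
$t\partial_t\beta_u$ is admissible, uniformly in $u$, and
$\fz(t\partial_t\beta_u)=\beta_u(\infty)-\int_M\str(\alpha\,\mathsf a_m)$. Integrate in
$u$. On a closed manifold the same computation applies with no estimates at infinity.
\end{proof}

\section{Cheeger-M\"uller theorem on manifolds with cusps}\label{final}

\begin{proof}[Proof of Theorems \ref{existence} and \ref{general}]
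Assume first that the structure is exact. We reattach the invariant part in two
steps. \medskip

\emph{Step 1: the part with a spectral gap.} Let
$\cC^1=\ker(\ell:\cC\oplus\cL(V_1)\to V_1)$, which is a Fredholm complex. Its long
exact sequence contains the map $H^*(M,E)\oplus H_+\to H_+\oplus H_-$. Cancelling
$H_+$ leaves
\[
\cdots\to H^q(\cC^1)\to H^q(M,E)\to H^q_-\to H^{q+1}(\cC^1)\to\cdots .
\]
Extending the $H_0$-component of a form by its constant value at the cut defines a
chain map $\cC^1\to\cD$. It maps this sequence to \eqref{IH}, up to signs. By the
five lemma, $H^*(\cC^1)=IH^*(M,E)$.

Use a unit element of $\det H_-$ to regard $\xi$ as an element of $\det IH^*(M,E)$.
Theorem \ref{glue} and Proposition \ref{explicit}(1) give
\begin{equation}\label{step1}
\log\|\xi\|^{RS}_{\cC^1}=\log\|\xi\|^{RS}_{\cC}+\fc-\tfrac12t_V
+\tfrac14\chi_N\log2-\tfrac12\chi(V_1)\log2 .
\end{equation}

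\emph{Step 2: the part that violates the Witt condition.} The complex of $M$ is
$\ker(\ell:\cC^1\oplus\cL(H_0)\to H_0)$. The half-line contributes
$\lambda^{-1/2}$ to $G_q$. The contribution of $\cC^1$ is $A_q/\lambda$ plus a
function holomorphic near $0$, where $A_q=\iota\iota^*$ is formed with
$\iota:\ker\Delta_q(\cC^1)\to H_0^q$. So Proposition \ref{relative} applies, and
\[
\LIM_0f_q=\log\det\nolimits'A_q ,
\]
where $\det'$ is the product of the nonzero eigenvalues.

The heat operator of $M$ differs from that of $\cC\oplus\cL(V)$ by an operator of
trace class. With Theorem \ref{limit} and the formulas of \S\ref{oned}, this proves
Theorem \ref{existence}(1). Since $\cL(H_0)$ has torsion $1$, we also obtain
\[
\log T(M,E)=\log T(\cC^1)+\frac12\sum_q(-1)^q\log\det\nolimits'A_q-\frac12\chi(H_0)\log2 .
\]

The $H_0$-component of a harmonic $L^2$ form on $M$ is constant on $\U$, and hence
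zero. Every element of $\dom d$ in $\cC^1$ extends to one on $M$. It follows that
$\ker\Delta_q$ is isometrically the kernel of $\iota$ on $\ker\Delta_q(\cC^1)$. This
proves Theorem \ref{existence}(2). It also shows that the norm on $\det IH^q(M,E)$
defined in \S\ref{pre} is $(\det'A_q)^{1/2}$ times the $L^2$ norm of $\cC^1$. These
factors enter with exponent $(-1)^{q+1}$ and cancel those in $T(M,E)$. Together
with \eqref{step1} we get
\begin{equation}\label{step2}
\log\|\xi\|^{RS}_M=\log\|\xi\|^{RS}_{\cC}+\fc-\tfrac12t_V-\tfrac14\chi_N\log2 .
\end{equation}

\emph{Step 3: the double.} Apply Theorem \ref{glue} to the second complex in
\eqref{cut}. After cancelling $H^*(\cI_R)$ against the diagonal in
$H^*(N,E)^{\oplus2}$, its long exact sequence is the Mayer-Vietoris sequence. By
Proposition \ref{explicit}(3),
\[
\log\|\xi\otimes\xi\otimes\eta^{-1}\|^{RS}_{DM_R}
=\log\|\xi\otimes\xi\|^{RS}_{\cC_R}-t_V-\tfrac12\chi_N\log2 .
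\]
By Theorem \ref{limit}, half of the right side tends to
$\log\|\xi\|^{RS}_{\cC}-\frac12t_V-\frac14\chi_N\log2$. Comparison with
\eqref{step2} proves Theorem \ref{general} for exact structures. \medskip

\emph{Step 4: general cusp structures.} Theorem \ref{existence}(1) follows from the
exact case and Proposition \ref{anomaly}.

The class in $IH^*(M,E)$ of a closed $L^2$ form is the class of its
$\cC^1$-component, because the remaining part is a multiple of $dr$ and is exact in
$\cD$. Since $d$ has closed range in $\cC^1$, this class depends only on the reduced
$L^2$-cohomology class. Hence Theorem \ref{existence}(2) persists, and $|\cdot|_M$
changes by the factor $|\cdot|_1/|\cdot|_0$.

Thus, in passing from the exact structure to $(g,h)$, $\log\|\xi\|^{RS}_M$ changes
by the integral in Proposition \ref{anomaly}. The logarithm of the Ray-Singer norm
of $DM_R$ changes by the corresponding integral for the cut off perturbation. The
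cut off perturbations obey \eqref{decay} uniformly in $R$, and agree with the
original one for $r\le R-3$. By dominated convergence, the second integral tends to
twice the first. So Theorem \ref{general} persists as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In a local flat frame over $\U$ we have
\[
\log\det h=\log\det h^N-2r\sum\nolimits_ww\operatorname{rank}E_w+\tr\alpha_h .
\]
The left side is locally constant. By \eqref{decay}, letting $r\to\infty$ shows
that $\sum_ww\operatorname{rank}E_w=0$, that $\det h^N$ is flat, and that
$\tr\alpha_h=0$. So the metric on $E$ over $DM_R$ has flat determinant, equal to
$\det h$ on both halves.

On a closed manifold of any dimension, the Ray-Singer and Reidemeister norms agree
whenever the determinant metric is flat, by \cite{Che,Mu1,Mu2} and
\cite[Theorem 0.2]{BZ}. Reidemeister norms are multiplicative in the Mayer-Vietoris
sequence \cite{Mil}. Therefore, for every $R$,
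\[
\|\xi\otimes\xi\otimes\eta^{-1}\|^{RS}_{DM_R}=\frac{(\|\xi\|^R_M)^2}{\tau(N,E)} .
\]
Inserting this into Theorem \ref{general} completes the proof.
\end{proof}

\begin{thebibliography}{ARS2}

\bibitem[ARS1]{ARS1} P. Albin, F. Rochon and D. Sher, \emph{Resolvent, heat kernel,
and torsion under degeneration to fibered cusps}, Mem. Amer. Math. Soc. 269 (2021).

\bibitem[ARS2]{ARS2} P. Albin, F. Rochon and D. Sher, \emph{Analytic torsion and
R-torsion of Witt representations on manifolds with cusps}, Duke Math. J. 167
(2018); arXiv:1411.1105.

\bibitem[BZ]{BZ} J.-M. Bismut and W. Zhang, \emph{An extension of a theorem by
Cheeger and M\"uller}, Ast\'erisque 205 (1992).

\bibitem[BL]{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct.
Anal. 108 (1992).

\bibitem[BFK1]{BFK1} D. Burghelea, L. Friedlander and T. Kappeler,
\emph{Meyer-Vietoris type formula for determinants of elliptic differential
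operators}, J. Funct. Anal. 107 (1992).

\bibitem[BFK2]{BFK2} D. Burghelea, L. Friedlander and T. Kappeler, \emph{On the
determinant of elliptic boundary value problems on a line segment}, Proc. Amer.
Math. Soc. 123 (1995).

\bibitem[CV]{CV} F. Calegari and A. Venkatesh, \emph{A torsion Jacquet-Langlands
correspondence}, Ast\'erisque 409 (2019); arXiv:1212.3847.

\bibitem[Che]{Che} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann.
of Math. 109 (1979).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry of
complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[GS]{GS} M. Gromov and M. Shubin, \emph{Von Neumann spectra near zero},
Geom. Funct. Anal. 1 (1991).

\bibitem[Ha]{Ha} A. Hassell, \emph{Analytic surgery and analytic torsion}, Comm.
Anal. Geom. 6 (1998).

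\bibitem[LP]{LP} P. Lax and R. Phillips, \emph{Scattering theory for automorphic
functions}, Princeton University Press, 1976.

\bibitem[Les]{Les} M. Lesch, \emph{A gluing formula for the analytic torsion on
singular spaces}, Anal. PDE 6 (2013).

\bibitem[MM]{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued
harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of
Math. 78 (1963).

\bibitem[Mil]{Mil} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72
(1966).

\bibitem[MuMu]{MuMu} J. M\"uller and W. M\"uller, \emph{Regularized determinants of
Laplace-type operators, analytic surgery, and relative determinants}, Duke Math. J.
133 (2006).

\bibitem[Mu1]{Mu1} W. M\"uller, \emph{Analytic torsion and R-torsion of Riemannian
manifolds}, Adv. Math. 28 (1978).

\bibitem[Mu2]{Mu2} W. M\"uller, \emph{Analytic torsion and R-torsion for unimodular
representations}, J. Amer. Math. Soc. 6 (1993).

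\bibitem[MP]{MP} W. M\"uller and J. Pfaff, \emph{Analytic torsion of complete
hyperbolic manifolds of finite volume}, J. Funct. Anal. 263 (2012).

\bibitem[MR1]{MR1} W. M\"uller and F. Rochon, \emph{Analytic torsion and
Reidemeister torsion of hyperbolic manifolds with cusps}, Geom. Funct. Anal. 30
(2020); arXiv:1903.06199.

\bibitem[MR2]{MR2} W. M\"uller and F. Rochon, \emph{On the growth of torsion in the
cohomology of some arithmetic groups of $\mathbb Q$-rank one}, preprint, 2024.

\bibitem[Pf]{Pf} J. Pfaff, \emph{A gluing formula for the analytic torsion on
hyperbolic manifolds with cusps}, J. Inst. Math. Jussieu 16 (2017).

\bibitem[Rai]{Rai} J. Raimbault, \emph{Asymptotics of analytic torsion for
hyperbolic three-manifolds}, arXiv:1212.3161.

\bibitem[RS]{RS} D. B. Ray and I. M. Singer, \emph{R-torsion and the Laplacian on
Riemannian manifolds}, Adv. Math. 7 (1971).

\bibitem[Sim]{Sim} B. Simon, \emph{Functional integration and quantum physics},
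Academic Press, 1979.

\bibitem[Ver]{Ver} B. Vertman, \emph{Cheeger-M\"uller theorem on manifolds with
cusps}, Math. Z. 291 (2019); arXiv:1411.0615.

\bibitem[Vi]{Vi} S. Vishik, \emph{Generalized Ray-Singer conjecture I. A manifold
with a smooth boundary}, Comm. Math. Phys. 167 (1995).

\end{thebibliography}

\end{document}
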